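\documentclass{amsart}
\usepackage{amssymb,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{problem}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\G}{\mathcal G}
\newcommand{\calC}{\mathcal C}
\newcommand{\calE}{\mathcal E}
\newcommand{\calH}{\mathcal H}
\newcommand{\calK}{\mathcal K}
\newcommand{\dir}{\mathscr D}
\newcommand{\diff}{\mathrm d}
\newcommand{\diffA}{\mathrm{dA}}
\newcommand{\e}{\mathrm e}
\newcommand{\bz}{\mathbf z}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title[The least likely hole for random zeros]
{The least likely hole for random zeros: torsion and quadrature domains}
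\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the isoperimetric problem for large holes in the zero set of the Gaussian Entire Function (GEF): in the scaling limit, the disk is the unique set of a given area that is least likely to be free of zeros. This follows from a sharp comparison with the torsional rigidity. Whatever the shape of the hole, the exponential rate of the hole probability lies between $1$ and $\e^2$ times the rate for the Ginibre ensemble. The proof rests on a monotonicity formula for quadrature domains.

When the coefficients of the GEF diffuse, we show that the maximum of the torsion function is the exact exponent for the persistence of a hole. For the disk this closes a gap left by Hough. We also answer a question of Nishry and Wennman on the shapes of forbidden regions: all classical quadrature domains occur, and a smoothly bounded set occurs if and only if its boundary is real-analytic.
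\end{abstract}
\maketitle

\section{Introduction and main results}

\subsection{Random zeros and the geometry of holes}
This paper concerns the way in which a large hole in a random zero set depends on its shape. For a Poisson process, the probability of a hole depends only on the area. For the Ginibre ensemble, it is governed by a linear electrostatic problem \cite{AR,ASZ}. For random zeros, the corresponding problem is nonlinear and has a free boundary.

The Gaussian Entire Function (GEF) is
\[
F_L(z)=\sum_{n\ge0}\xi_na_nz^n,\qquad a_n=\frac{L^n}{\sqrt{n!}},
\]
with independent standard complex Gaussians $\xi_n$. Its zeros form an isometry-invariant process with $L^2/\pi$ points per unit area \cite{HKPV}. For a bounded Borel set $\G$, let $\calH_L(\G)$ be the event that $F_L$ has no zeros in $\G$. Sharpening a result of Sodin and Tsirelson \cite{ST}, Nishry \cite{N} proved that
\begin{equation}\label{eq:disk}
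\log\PP(\calH_L(\D))=-\big(\tfrac{\e^2}{4}+o(1)\big)L^4,\qquad L\to\infty,
\end{equation}
and asked for the geometric quantity that replaces $\e^2/4$ for other domains. Ghosh and Nishry \cite{GN} found that on $\calH_L(\D)$ the limiting density of zeros also vanishes in the annulus $1<|z|<\sqrt\e$. Nishry and Wennman \cite{NW} then treated smooth Jordan domains. They expressed the rate through a constrained extremal problem, and proved that the \emph{forbidden region}, where the density vanishes, is a quadrature domain.

The extremal problem can be solved explicitly only for special holes. We address three questions about general ones.

\begin{problem}\label{p:iso}
\emph{Which hole of a given area is the least likely?}
\end{problem}
\begin{problem}\label{p:dyn}
\emph{If the coefficients diffuse, how unlikely is it that a hole persists?}
\end{problem}
\begin{problem}\label{p:shape}
\emph{Which sets occur as forbidden regions?}
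\end{problem}

Problem~\ref{p:dyn} originates with Hough \cite{Hough}, and Problem~\ref{p:shape} is \cite[Problem~1.1]{NW}.

\subsection{The isoperimetric problem and torsional rigidity}
The answer to Problem~\ref{p:iso} requires no regularity, and the competing sets may depend on $L$.

\begin{thm}\label{thm:iso}
Let $\G_L$ be Borel sets of area at most $\pi$, all contained in some fixed disk. Then
\[
\log\PP(\calH_L(\G_L))\ge-\big(\tfrac{\e^2}{4}+o(1)\big)L^4,\qquad L\to\infty .
\]
If equality holds, then $\min_{a\in\C}|\G_L\triangle\D(a,1)|\to0$.
\end{thm}

We do not know whether the confinement to a fixed disk can be dropped.

Theorem~\ref{thm:iso} comes from an inequality for each individual shape. A \emph{Lipschitz hole} is a non-empty bounded open set with Lipschitz boundary, of arbitrary topology. Its \emph{torsion function} $\tau_\G$ solves $\Delta\tau_\G=-2$ in $\G$ and vanishes outside $\G$. We normalize the \emph{torsional rigidity} as
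\[
T(\G)=\frac1\pi\int\tau_\G\,\diffA,\qquad\text{so that }T(\D)=\tfrac14 .
\]

\begin{thm}\label{thm:comp}
For every Lipschitz hole, the limit $\calE(\G)=-\lim L^{-4}\log\PP(\calH_L(\G))$ exists and satisfies
\[
T(\G)\le\calE(\G)\le\e^2\,T(\G).
\]
Both constants are optimal.
\end{thm}

An integration by parts shows that $T(\G)$ is the rate found by Adhikari and Reddy \cite{AR} for Ginibre holes. Thus the factor $\e^2$ by which the two processes differ on disks is the largest possible. For the disk-like domains of \cite{NW} one has $\calE(\G)=\e^2r^4/4$, with $r$ a conformal radius. In that special case the upper bound is the inequality $r^4\le4T(\G)$ of P\'olya and Szeg\H{o} \cite{PS}.

\subsection{Persistent holes}
Replace the $\xi_n$ by independent stationary complex Ornstein--Uhlenbeck processes with $\EE\,\xi_n(s)\overline{\xi_n(t)}=\e^{-|t-s|/2}$. Let $\calH_L(\G;t)$ be the event that $\G$ stays free of zeros throughout the time interval $[0,t]$. Hough \cite{Hough} proved that the exponential rate at which $\PP(\calH_L(\D;t))$ decays in $t$ lies between
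\[
\e^{(\frac13-o(1))L^2}\qquad\text{and}\qquad\e^{(\frac12+o(1))L^2}.
\]
Here the torsion function gives the exact exponent for every shape.

\begin{thm}\label{thm:dyn}
Let $\G$ be a Lipschitz hole and $M=\max\tau_\G$. As $L\to\infty$,
\[
\PP(\calH_L(\G;t))=\exp\big(-t\,\e^{(M+o(1))L^2}\big)
\]
uniformly for $t\ge1$. Moreover, $\PP(\calH_L(\G;t))\le\exp\big(-\frac t8(\e^{ML^2}-4)\big)$ for all $L,t>0$.
\end{thm}

For the unit disk, $M=\frac12$. In general $M\le|\G|/2\pi$ by Talenti's theorem \cite{Tal}, so the disk is extremal in this problem too.

\subsection{The shapes of forbidden regions}
For a Lipschitz hole, the zero counting measure divided by $L^2$ and conditioned on $\calH_L(\G)$ converges to a deterministic measure $\mu_\G$ (Proposition~\ref{prop:limit}). We call an open set $\Omega\supset\overline\G$ the \emph{forbidden region} of $\G$ if
\[
\mu_\G-\tfrac1\pi\chi_{\C\setminus\Omega}\,\diffA\quad\text{is carried by }\partial\G .
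\]
This determines $\Omega$ up to a null set.

Let $\nu=\sum_\lambda\rho_\lambda\delta_\lambda$ be a finite sum with weights $\rho_\lambda>0$. The \emph{classical quadrature domain} $\Omega_\nu$ is the smallest open set containing the \emph{nodes} $\lambda$ on which $\int u\,\diff\nu\le\frac1\pi\int_{\Omega_\nu}u\,\diffA$ for all integrable subharmonic $u$; see \cite{Sakai1}. The main theorem of \cite{NW} says that the forbidden region of a $C^2$ Jordan domain is of this form. We prove results in the converse direction. Call a smoothly bounded open set \emph{analytic} if it is bounded and its boundary consists of finitely many disjoint real-analytic Jordan curves.

\begin{thm}\label{thm:shape}
{\rm(a)} Every classical quadrature domain is the forbidden region of an analytic hole. If the quadrature domain is connected, the hole can be chosen connected.

{\rm(b)} A bounded open set with $C^1$ boundary is a forbidden region if and only if it is analytic. The hole can then be chosen analytic.
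\end{thm}

For instance, every ellipse is a forbidden region. The holes we construct have nontrivial topology, and this cannot be avoided.

\begin{thm}\label{thm:obstr}
There is an absolute constant $c>0$ with the following property. If $\Omega_\nu$ is the forbidden region of a $C^2$ Jordan domain, then any circle through three nodes $\lambda_1,\lambda_2,\lambda_3$ has radius at least $c\sqrt{\rho_{\lambda_1}}$.
\end{thm}

So three unit masses at the vertices of a small equilateral triangle give a forbidden region that comes from no smooth Jordan domain. We do not characterize the regions that do.

\subsection{From the extremal problem to torsion}
The rate in Theorem~\ref{thm:comp} is
\begin{equation}\label{eq:extremal}
\calE(\G)=\frac1{2\pi}\min\Big\{\int\big(|\nabla v|^2+4v\big)\diffA:\ v\ge0\text{ on }\C,\ \Delta v=2\text{ in }\G\Big\},
\end{equation}
where $v$ represents $\frac12|z|^2-L^{-2}\log|F_L|$. Symmetrization does not preserve the constraint $\Delta v=2$. We argue instead in three steps.

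\smallskip\noindent{\sc Step 1:} \emph{Duality.}
The Lagrange multiplier for $v\ge0$ is a positive measure $\nu$. It suffices to bound the Green energy of $\nu$ in $\G$ minus the energy of the quadrature domain of $\nu$.

\smallskip\noindent{\sc Step 2:} \emph{Eliminating the hole.}
We sweep $\nu$ out to density $s/\pi$, for $1\le s\le\e$. This gives shrinking quadrature domains $\Omega_s$ with potentials $w_s$. By the maximum principle, the Green energy minus $2\pi\e^2T(\G)$ is bounded in terms of $w_\e$ alone.

\smallskip\noindent{\sc Step 3:} \emph{Monotonicity.}
The remaining inequality follows by integration from the fact that $s\int w_s$ decreases with $s$. The number $\e$ enters through $\int_1^\e\diff s/s=1$.

\subsection{Related work}
The functional in \eqref{eq:extremal} is that of Zeitouni and Zelditch \cite{ZZ}, written in terms of potentials. Its link with hole events is due to \cite{GN,NW}. Dinh, Ghosh and Wu \cite{DGW} treat holes of general topology on compact Riemann surfaces, and Du \cite{Du} studies power-exponential weights. We need large deviation bounds for the GEF beyond Jordan domains, so we prove them in \S\ref{s:prob}. The methods there are adapted from the change of variables in \cite{ZZ,GN} and from the determinant estimate in \cite{N}.

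The monotonicity formula combines Sakai's quadrature inequality \cite{Sakai1} with the subharmonic function used by Weinberger \cite{W} in his proof of Serrin's symmetry theorem. In Theorem~\ref{thm:dyn}, the lower bound extends Hough's construction for the disk. The upper bound starts from Jensen's formula, as his does, but uses a Hardy inequality in place of his sampling in time. The sufficient condition in Lemma~\ref{lem:verif} is a version of \cite[Lemma~10.2]{NW}.

\subsection{Structure of the paper}
After the preliminaries in \S\ref{s:prelim}, we prove the monotonicity formula in \S\ref{s:mono} and apply it to \eqref{eq:extremal} in \S\ref{s:extremal}. Theorems~\ref{thm:iso} and~\ref{thm:comp} are deduced in \S\ref{s:prob}. Persistent holes are treated in \S\ref{s:dyn}, and the shapes of forbidden regions in \S\ref{s:shape}.

\section{Preliminaries and notation}\label{s:prelim}

\subsection{Notational conventions}
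Integrals with no measure indicated are with respect to area. We write $H^1=H^1(\C)$, denote its dual by $H^{-1}$, and put
\[
\dir(u,v)=\int\nabla u\cdot\nabla v,\qquad \dir(u)=\dir(u,u),\qquad J_s(u)=\dir(u)+4s\int u,\qquad J=J_1 .
\]
Let $\calC=\{u\in H^1\cap L^1:u\ge0\}$. By Nash's inequality, the sublevel sets of $J_s$ in $\calC$ are weakly compact in $H^1$. To a function $v$ we attach the distribution
\[
\mu_v=\tfrac1{2\pi}(2-\Delta v).
\]
For entire $F$ let $F^*(z)=F(z)\e^{-L^2|z|^2/2}$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:CS}
\sum_{n\ge0}(1+n)a_n|z|^n\le C(1+L|z|)^4\e^{L^2|z|^2/2}.
\end{equation}
If $F=\sum b_na_nz^n$, Cauchy's estimate on the circle $|z|=\sqrt n/L$ gives
\begin{equation}\label{eq:cauchy}
|b_n|\le C(1+n)^{1/4}\max_{|z|\le R}|F^*(z)|,\qquad n\le R^2L^2 .
\end{equation}

\subsection{Logarithmic potentials}\label{ss:pot}
Put $U^\mu(z)=\int\log|z-w|\,\diff\mu(w)$ and $\Sigma(\mu)=\int U^\mu\diff\mu$. We use two standard facts \cite[Theorems~3.2.12 and 3.2.13]{Hor}. First, a sequence of subharmonic functions on $\C$ that is locally uniformly bounded above either tends locally uniformly to $-\infty$ or has a subsequence converging in $L^1_{\rm loc}$. Second, if subharmonic functions $u_k$ converge in $L^1_{\rm loc}$ to the subharmonic function $u$, then \emph{Hartogs' lemma} gives $\limsup\sup_K(u_k-g)\le\sup_K(u-g)$ for compact $K$ and continuous $g$.

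If positive measures $\mu_k$ on a compact set $K$ converge weakly to $\mu$, then $U^{\mu_k}\to U^\mu$ in $W^{1,1}_{\rm loc}$, and locally uniformly off $K$.

\subsection{The torsion function}
For a bounded Borel set $\G$, let $H^1_\G$ consist of the functions in $H^1$ that vanish a.e.\ outside $\G$. It is a Hilbert space under $\dir$, and equals $H^1_0(\G)$ for a Lipschitz hole. Define $\tau_\G\in H^1_\G$ by
\[
\dir(\tau_\G,\phi)=2\int\phi,\qquad\phi\in H^1_\G .
\]
Then $\tau_\G\ge0$ and $T(\G)=\frac1\pi\int\tau_\G=\frac1{2\pi}\dir(\tau_\G)$. The Saint-Venant inequality states that
\begin{equation}\label{eq:SV}
T(\G)\le|\G|^2/4\pi^2,
\end{equation}
with equality only for disks, up to null sets. In this generality it follows by applying Schwarz symmetrization \cite{PS} to $2\pi T(\G)=\max_{\phi\in H^1_\G}(4\int\phi-\dir(\phi))$, with \cite{BZ} for the case of equality.

\subsection{The obstacle problem}\label{ss:obst}
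Let $s>0$ and $0\le f\in C_c^\infty(\C)$, and let $O$ be an open set with bounded complement. Suppose that $w\in\calC$ minimizes $J_s(u)-4\int fu$ among $u\in\calC$ with $u-w\in H^1_0(O)$. By the classical theory \cite[Ch.~IV]{KS}, $w\in C^{1,1}_{\rm loc}(O)$ and
\begin{equation}\label{eq:obst}
\Delta w=2(s-f)\chi_{\{w>0\}}\le2(s-f)\qquad\text{a.e.\ in }O .
\end{equation}
Moreover, $w$ has compact support. Indeed, outside a disk containing $\supp f$ and $\C\setminus O$, the comparison principle bounds $w$ by the radial solution $s\big(R^2\log\frac R{|z|}-\frac12(R^2-|z|^2)\big)\chi_{\{|z|<R\}}$ for large $R$.

\section{A monotonicity formula for quadrature domains}\label{s:mono}

\subsection{Varying the density}
For a compactly supported positive measure $\nu\in H^{-1}$, put
\[
Q_\nu(s)=\max_{u\in\calC}\big(4\pi\nu(u)-J_s(u)\big),\qquad s>0 .
\]
In this subsection $\diff\nu=\frac1\pi f\,\diffA$ with $0\le f\in C_c^\infty$. Let $w_s$ be the maximizer, and set
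\[
\Omega_s=\{w_s>0\},\qquad W(s)=\int w_s .
\]
Let $\tau_s\in H^1_0(\Omega_s)$ solve $\Delta\tau_s=-2$. The function $Q_\nu$ is convex, and $-4W(s)$ is a subgradient at $s$. Varying $w_s$ by scalar multiples shows that $\dir(w_s)=2\int(f-s)w_s$. Hence
\begin{equation}\label{eq:Q}
Q_\nu(s)=2\int(f-s)w_s,\qquad Q_\nu(1)-Q_\nu(s)=4\int_1^sW(r)\,\diff r .
\end{equation}

\begin{lem}\label{lem:P}
For every $s>0$ we have $\int w_s\le s\int\tau_s$.
\end{lem}

\begin{proof}
We drop the index $s$. The function $\Phi=|\nabla\tau|^2+2\tau$ is subharmonic in $\Omega$, because
\[
\Delta\Phi=2|\nabla^2\tau|^2-4\ge(\Delta\tau)^2-4=0 .
\]
It is also integrable, with $\int_\Omega\Phi=4\int\tau$.

Let $d$ be the distance to $\C\setminus\Omega$. As $w\ge0$ is of class $C^{1,1}$, we have $w\le Cd^2$ and $|\nabla w|\le Cd$. Take cut-offs $0\le\kappa_\epsilon\le1$ in $C_c^\infty(\Omega)$, equal to $1$ on $\{d>\epsilon\}$, with $|\nabla^k\kappa_\epsilon|\le C\epsilon^{-k}$ for $k=1,2$. Then $\Delta(\kappa_\epsilon w)$ is uniformly bounded. By dominated convergence and \eqref{eq:obst},
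\[
0\le\int_\Omega\Phi\,\Delta(\kappa_\epsilon w)\longrightarrow2\int_\Omega(s-f)\Phi .
\]
Therefore
\[
2\int f\tau\le\int_\Omega f\Phi\le s\int_\Omega\Phi=4s\int\tau .
\]
Both $w$ and $\tau$ lie in $H_0^1(\Omega)$, so $2\int w=\dir(\tau,w)=2\int(f-s)\tau\le2s\int\tau$.
\end{proof}

\begin{prop}\label{prop:mono}
The function $s\mapsto sW(s)$ is non-increasing.
\end{prop}

\begin{proof}
Let $r<s$. By \eqref{eq:obst}, the function $w_r-w_s-(s-r)\tau_s$ is superharmonic in $\Omega_s$. Since $w_r\ge0$, its negative part lies in $H_0^1(\Omega_s)$, and therefore vanishes. Integrating and using Lemma~\ref{lem:P}, we get
\[
W(r)\ge W(s)+(s-r)\int\tau_s\ge\Big(1+\frac{s-r}{s}\Big)W(s).
\]
Iterating this along finer and finer partitions of $[r,s]$ gives $W(r)\ge\frac srW(s)$.
\end{proof}

\subsection{Comparison with the Green energy}

\begin{prop}\label{prop:key}
Let $\G$ be a bounded Borel set and $\nu\in H^{-1}$ a compactly supported positive measure. Then
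\[
4\pi\nu(p)-\dir(p)\le Q_\nu(1)+\e^2\dir(\tau_\G),\qquad p\in H^1_\G .
\]
\end{prop}

\begin{proof}
As a function of $\nu$, the quantity $Q_\nu(1)$ is convex and translation invariant, so mollification does not increase it. We may thus assume that $\diff\nu=\frac1\pi f\,\diffA$ with $f$ smooth. We may also assume that $p$ maximizes the left-hand side. Then $\dir(p,\phi)=2\int f\phi$ for $\phi\in H^1_\G$, and the left-hand side equals $\dir(p)$.

Put $q=p-\e\tau_\G$. Since $w_\e\ge0$, the function $\phi=(q-w_\e)^+$ belongs to $H^1_\G$. By \eqref{eq:obst},
\[
\dir(\phi)=\dir(q-w_\e,\phi)\le2\int(f-\e)\phi-2\int(f-\e)\phi=0 .
\]
Thus $q\le w_\e$, and \eqref{eq:Q} gives
\[
\dir(p)-\e^2\dir(\tau_\G)=\dir(q,p+\e\tau_\G)=2\int(f+\e)q\le2\int(f+\e)w_\e=Q_\nu(\e)+4\e W(\e).
\]
Finally, by Proposition~\ref{prop:mono},
\[
Q_\nu(1)-Q_\nu(\e)=4\int_1^\e sW(s)\,\frac{\diff s}s\ge4\e W(\e).\qedhere
\]
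\end{proof}

\section{The constrained extremal problem}\label{s:extremal}

\subsection{The sharp bound}
Let $\G$ be a bounded Borel set and $\tau=\tau_\G$. For $v\in H^1$ define $\Pi v\in H^1_\G$ by $\dir(\Pi v,\phi)=\dir(v,\phi)$ for all $\phi\in H^1_\G$. We interpret the constraints in \eqref{eq:extremal} through the class
\[
\calK_\G=\{v\in\calC:\ \Pi v+\tau=0\}=\{v\in\calC:\ \mu_v\text{ annihilates }H^1_\G\}.
\]
It contains a cut-off of $\frac12|z|^2$, so $J$ has a unique minimizer $v_\G$ in $\calK_\G$. From now on we \emph{define} $\calE(\G)=J(v_\G)/2\pi$ and $\mu_\G=\mu_{v_\G}$. Their probabilistic meaning is established in \S\ref{s:prob}.

\begin{thm}\label{thm:energy}
For every bounded Borel set, $T(\G)\le\calE(\G)\le\e^2T(\G)$.
\end{thm}

\begin{proof}
If $v\in\calK_\G$, then $J(v)\ge\dir(\Pi v)=\dir(\tau)$. This is the lower bound.

For the upper bound, let $v_k$ minimize $J(v)+k\dir(\Pi v+\tau)$ over $\calC$. Put
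\[
p=k(\Pi v_k+\tau),\qquad w=v_k+p,\qquad\ell(u)=\dir(w,u)+2\int u .
\]
Minimality means that $\ell\ge0$ on $\calC$ and $\ell(v_k)=0$. Choose $\kappa\in C_c^\infty$ with $0\le\kappa\le1$ and $\kappa=1$ near $\overline\G$. The formula $2\pi\nu(u)=\ell(\kappa u)$ defines a compactly supported positive measure $\nu\in H^{-1}$. For $u\in\calC$,
\[
4\pi\nu(u)-J(u)\le2\ell(u)-J(u)=2\dir(w,u)-\dir(u)\le\dir(w),
\]
so $Q_\nu(1)\le\dir(w)$. Also $2\pi\nu(p)=\ell(p)=\ell(w)$. Proposition~\ref{prop:key} now gives
\begin{align*}
\e^2\dir(\tau)&\ge2\ell(w)-\dir(p)-\dir(w)\\
&=J(v_k)+2\dir(v_k,p)+4\int p=J(v_k)+2k\dir(\Pi v_k+\tau).
\end{align*}
Hence any weak limit point $v$ of $(v_k)$, as $k\to\infty$, lies in $\calK_\G$ and has $J(v)\le\e^2\dir(\tau)$.
\end{proof}

\subsection{The structure of the minimizer}

\begin{lem}\label{lem:struct}
The function $v_\G$ has compact support, and $\mu_\G$ is a positive measure. Outside $\overline\G$ we have $v_\G\in C^{1,1}_{\rm loc}$ and $\Delta v_\G=2\chi_{\{v_\G>0\}}$.
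\end{lem}

\begin{proof}
Everything except positivity follows from \S\ref{ss:obst} with $f=0$ and $O=\C\setminus\overline\G$.

Let $v$ minimize $J$ among the functions in $\calC$ that are at least $v_\G$ a.e.\ on $\G$. Upward variations give $\mu_v\ge0$. Hence $q=\Pi v+\tau$ satisfies $\dir(q,\phi)\ge0$ for $0\le\phi\in H^1_\G$, so $q\ge0$.

The function $h=v-q-v_\G$ has $\Pi h=0$, and $h\ge-q$ on $\G$. Thus $g=\min\{h^-,q\}$ lies in $H^1_\G$ and equals $h^-$ on $\G$. It follows that $\dir(g)=-\dir(h,g)=0$, so $h\ge0$ on $\G$. This makes $v-q$ a competitor in the problem defining $v$. Since $J(v-q)=J(v)-\dir(q)$, we get $q=0$. Hence $v\in\calK_\G$ and $J(v)\le J(v_\G)$, which forces $v=v_\G$.
\end{proof}

\section{Hole probabilities}\label{s:prob}

\subsection{Preliminary computations}\label{ss:comp}
Given a disk $B=\D(0,R)$, put $N=\lfloor R^2L^2\rfloor$, $\diff\beta=\frac1\pi\chi_B\diffA$ and $c_R=R^2(\log R-\frac12)$. The potential $U^\beta$ equals $\frac12|z|^2+c_R$ on $\overline B$ and $R^2\log|z|$ outside, and $\Sigma(\beta)=\frac14R^4+c_RR^2$.

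If $v\in H^1$ is compactly supported in $B$ and $\mu_v\ge0$, then $\mu=\chi_B\mu_v$ has mass $R^2$, and
\begin{equation}\label{eq:pot}
U^\mu=U^\beta-v,\qquad\Sigma(\mu)=\Sigma(\beta)-\frac{J(v)}{2\pi},\qquad\int|z|^2\diff\mu=\frac{R^4}2-\frac2\pi\int v .
\end{equation}
By Stirling's formula,
\begin{equation}\label{eq:stirling}
\log a_N=-c_RL^2+o(L^2),\qquad\sum_{n<N}\log a_n^2=\big(\tfrac12R^4-\Sigma(\beta)\big)L^4+o(L^4).
\end{equation}
For $\bz\in\C^N$ we write $P_\bz(z)=\prod_j(z-z_j)$ and $V(\bz)=\prod_{i\ne j}|z_i-z_j|$.

\subsection{The lower bound}

\begin{prop}\label{prop:lower}
Let $\G_L$ be Borel subsets of a fixed disk. Suppose that $\chi_{\G_L}\to\theta$ weak-$*$ in $L^\infty$ along a sequence $L\to\infty$, and put $\G=\{\theta=1\}$. Along this sequence,
\[
\liminf L^{-4}\log\PP(\calH_L(\G_L))\ge-\calE(\G).
\]
\end{prop}

\begin{proof}
Choose $B$ to contain $\supp v_\G$ and the closure of the fixed disk, and put $\mu=\chi_B\mu_\G$.

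\smallskip\noindent{\sc Step 1.}
We first spread $\mu$ over $B\setminus\G_L$. We claim that $\mu$ is in the $H^{-1}$-closure of the convex cone $\{(1-\theta)m:0\le m\in L^\infty(B)\}$. If $g\in H^1$ pairs non-negatively with this cone, then $g\ge0$ a.e.\ on $B\setminus\G$. Take $\kappa\in C_c^\infty(B)$ with $0\le\kappa\le1$ and $\kappa=1$ near $\overline\G\cup\supp v_\G$. Then $\kappa g^-\in H^1_\G$, so
\[
\mu(g)=\mu_\G(\kappa g^+)+\frac1\pi\int_B(1-\kappa)g\ge0 .
\]
The claim follows from the Hahn--Banach theorem.

By Rellich's theorem, $(1-\chi_{\G_L})m\to(1-\theta)m$ in $H^{-1}$. A diagonal argument thus gives probability densities $\sigma_L\le L$ on $B\setminus\G_L$ with $R^2\sigma_L\to\mu$ in $H^{-1}$. In particular $R^4\Sigma(\sigma_L)\to\Sigma(\mu)$.

By the law of large numbers, there are sets $A_L\subset(B\setminus\G_L)^N$ of configurations of distinct points, with $\sigma_L^{\otimes N}(A_L)\to1$, such that $L^{-2}\sum\delta_{z_j}\to\mu$ weakly, uniformly for $\bz\in A_L$. Since $\log V\le CN^2$ on $B^N$, Jensen's inequality on $A_L$ gives
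\begin{equation}\label{eq:V}
\int_{A_L}V\ge L^{-N}\int_{A_L}V\,\diff\sigma_L^{\otimes N}\ge\exp\big(\Sigma(\mu)L^4-o(L^4)\big).
\end{equation}
Fix a small $\epsilon>0$ and put $r=(1+\epsilon)R$. By \S\ref{ss:pot}, \eqref{eq:pot} and \eqref{eq:stirling}, we have uniformly on $A_L$ that
\begin{equation}\label{eq:P}
\max_{\overline B}a_N|P_\bz^*|\le\e^{o(L^2)},\qquad\min_{|\zeta|=r}|P_\bz(\zeta)|\ge r^N\e^{-o(L^2)}.
\end{equation}

\smallskip\noindent{\sc Step 2.}
Next we suppress the tail of the series. The numbers
\[
t_j=\frac{a_{N+j}r^j}{a_N}\le\e^{\epsilon j}\prod_{i=0}^{j-1}\Big(1+\frac i{N+1}\Big)^{-1/2}
\]
satisfy $t_j\le\e^{-2\epsilon j}$ for $j\ge20\epsilon N$, when $L$ is large. Consider the event that
\[
1\le\e^{\epsilon^2N}|\xi_N|\le2,\qquad
|\xi_{N+j}|\le\begin{cases}\e^{-N},&1\le j<20\epsilon N,\\ \e^{\epsilon j},&j\ge20\epsilon N.\end{cases}
\]
It has probability at least $\e^{-41\epsilon N^2}$, and on it $\sum_{j\ge1}|\xi_{N+j}|t_j=O(\e^{-20\epsilon^2N})$. We condition on such values of $(\xi_n)_{n\ge N}$.

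\smallskip\noindent{\sc Step 3.}
For $\bz\in A_L$ there is a unique choice of $(\xi_n)_{n<N}$ for which $F_L$ vanishes at $z_1,\dots,z_N$. Write $F_L=P_\bz\Psi$, so that
\[
\Psi(z)=\frac1{2\pi\mathrm i}\oint_{|\zeta|=r}\frac{F_L(\zeta)\,\diff\zeta}{P_\bz(\zeta)(\zeta-z)},\qquad z\in\overline B .
\]
The terms of $F_L$ with $n<N$ contribute nothing to this integral, and the term $n=N$ contributes $\xi_Na_N$. By \eqref{eq:P} and Step~2, $\Psi=(1+o(1))\xi_Na_N$ on $\overline B$.

Thus the $z_j$ are the only zeros in $B$, and $\calH_L(\G_L)$ occurs. Moreover, \eqref{eq:cauchy} and \eqref{eq:P} give $|\xi_n|\le1$ for $n<N$, so the Gaussian density of these coefficients is at least $(\pi\e)^{-N}$.

The map $\bz\mapsto(\xi_n)_{n<N}$ is at most $N!$-to-one on $A_L$. Differentiating the equations $F_L(z_j)=0$ shows that its real Jacobian is
\[
\frac{\prod_j|F_L'(z_j)|^2}{V(\bz)\prod_{n<N}a_n^2}=V(\bz)\,\frac{\prod_j|\Psi(z_j)|^2}{\prod_{n<N}a_n^2}\ge V(\bz)\exp\big(-\Sigma(\beta)L^4-2\epsilon^2N^2-o(L^4)\big),
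\]
where we used \eqref{eq:stirling}. We integrate over $A_L$ and use \eqref{eq:V} and \eqref{eq:pot}. The lower limit is then at least $\Sigma(\mu)-\Sigma(\beta)-C\epsilon=-\calE(\G)-C\epsilon$, with $C$ independent of $\epsilon$.
\end{proof}

\subsection{The upper bound and the conditional limit}
Put $v_L=-L^{-2}\log|F_L^*|$. Then $\mu_{v_L}$ is the zero counting measure divided by $L^2$.

\begin{prop}\label{prop:limit}
For a Lipschitz hole, $L^{-4}\log\PP(\calH_L(\G))\to-\calE(\G)$. Conditionally on $\calH_L(\G)$, we have $\mu_{v_L}\to\mu_\G$ vaguely in probability.
\end{prop}

\begin{proof}
Let $E_L$ be the event that $|\xi_n|\le L^3(1+n)$ for all $n$. Its complement has probability $O(\e^{-L^6})$. On $E_L$ we have $|F_L^*|\le C_BL^7$ on any disk $B$, by \eqref{eq:CS}.

\smallskip\noindent{\sc Step 1.}
Let $f\in C_c^\infty(B)$ satisfy $\Delta f\le2$, and put $\sigma=R^{-2}\chi_B\mu_f$. The covariance matrix of $(F_L^*(z_j))_{j\le N}$ dominates that of the first $N$ terms of the series. Its determinant $K(\bz)$ therefore satisfies
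\[
K(\bz)\ge V(\bz)\,\e^{-L^2\sum|z_j|^2}\prod_{n<N}a_n^2 .
\]
By \eqref{eq:pot} and \eqref{eq:stirling}, $\int\log K\,\diff\sigma^{\otimes N}\ge-\frac1{2\pi}\dir(f)L^4-o(L^4)$. The density of this Gaussian vector is at most $\pi^{-N}/K(\bz)$. So for fixed $0<\gamma<1$,
\[
\EE\Big[K(\bz)\prod_j|F_L^*(z_j)|^{-2\gamma};\,E_L\Big]\le\e^{o(L^4)},\qquad\bz\in B^N .
\]
We integrate against $\sigma^{\otimes N}$, apply Jensen's inequality in $\bz$ and then Markov's inequality, and let $\gamma\to1$. The result is
\begin{equation}\label{eq:upper}
\limsup L^{-4}\log\PP\Big(E_L,\ 2\int_Bv_L\,\diff\mu_f\ge t\Big)\le-t+\frac{\dir(f)}{2\pi},\qquad t\in\mathbb R .
\end{equation}

\smallskip\noindent{\sc Step 2.}
For $v\ge0$ with $\Delta v\le2$, let $I(v)$ be the supremum, over $B$ and $f$ as above, of
\[
2\int_Bv\,\diff\mu_f-\frac{\dir(f)}{2\pi}=\frac1{2\pi}\Big(4\int_Bv-2\int v\Delta f-\dir(f)\Big).
\]
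We claim that $I(v)\ge J(v)/2\pi$, where $J(v)=\infty$ if $v\notin\calC$. If $\int v=\infty$, take $f=0$. Otherwise take $f=(1-\eta)\kappa(\cdot/r)\,(v*\rho*\rho)$, with a radial mollifier $\rho$ and a cut-off $\kappa$ equal to $1$ near the origin. For $0<\eta<1$ and large $r$ we have $\Delta f\le2$. Letting $r\to\infty$ and then $\eta\to0$ gives
\[
2\pi I(v)\ge4\int v+2\dir(v*\rho)-\dir(v*\rho*\rho)\ge4\int v+\dir(v*\rho).
\]
The claim follows as $\rho$ tends to a point mass.

\smallskip\noindent{\sc Step 3.}
Let $Y\subset L^1_{\rm loc}$ be closed. By \eqref{eq:upper} with $f=0$, we may discard the event $\int_\D v_L>t$ for a large fixed $t$. On what remains of $E_L\cap\calH_L(\G)\cap\{v_L\in Y\}$, the compactness in \S\ref{ss:pot} shows that for large $L$ the function $v_L$ lies in any prescribed neighbourhood of the compact set
\[
\Big\{v\in Y:\ v\ge0,\ \Delta v\le2,\ \Delta v=2\text{ in }\G,\ \int_\D v\le t\Big\}.
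\]
Since $H^1_\G=H^1_0(\G)$, the elements of this set with $J<\infty$ belong to $\calK_\G$. Covering it by finitely many open half-spaces of the kind in \eqref{eq:upper}, we obtain
\[
\limsup L^{-4}\log\PP\big(\calH_L(\G),\,v_L\in Y\big)\le-\frac1{2\pi}\inf_{Y\cap\calK_\G}J .
\]
Taking $Y=L^1_{\rm loc}$ and using Proposition~\ref{prop:lower} gives the first assertion. If $v_\G\notin Y$, the infimum exceeds $J(v_\G)$, because minimizing sequences in $\calK_\G$ converge to $v_\G$ in $L^1_{\rm loc}$. So $v_L\to v_\G$ in conditional probability, which gives the second assertion.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:iso}]
Any sequence $L\to\infty$ has a subsequence along which $\chi_{\G_L}\to\theta$ weak-$*$. The set $\G=\{\theta=1\}$ has $|\G|\le\int\theta\le\pi$. By Proposition~\ref{prop:lower}, Theorem~\ref{thm:energy} and \eqref{eq:SV},
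\[
\liminf L^{-4}\log\PP(\calH_L(\G_L))\ge-\e^2T(\G)\ge-\e^2/4 .
\]
If equality holds, $\G$ is a unit disk up to a null set. Then $|\G_L\cap\G|\to\pi$, and so $|\G_L\triangle\G|\to0$ along the subsequence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:comp}]
The limit and the bounds are given by Proposition~\ref{prop:limit} and Theorem~\ref{thm:energy}. The upper bound is attained by \eqref{eq:disk}.

To see that the lower bound is optimal, let $\G\subset\D$ and $M=\max\tau_\G\le\frac12$. Define $v=M-\tau_\G$ in $\D$ and $v=(M-\sqrt M(|z|-1))^+$ outside. Then $v\in\calK_\G$ and
\[
J(v)=2\int\tau_\G+4\Big(\pi M-\int\tau_\G\Big)+O(M^{3/2}).
\]
It is therefore enough to find holes with $M\to0$ and $\int\tau_\G\sim\pi M$. By \cite{CM}, for any $k>0$ one can remove finer and finer arrays of small disks from $\D$ so that the torsion functions converge in $L^2$ to the solution $u\in H_0^1(\D)$ of $-\Delta u+ku=2$. As $u\le2/k$, Hartogs' lemma applied to $\tau_\G+\frac12|z|^2$ gives $\limsup M\le2/k$. Finally, $k\int u\to2\pi$ as $k\to\infty$.
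\end{proof}

\section{Persistent holes}\label{s:dyn}

\subsection{A Hardy inequality on the hole event}
The process $\xi(t)=(\xi_n(t))_{n\ge0}$ is reversible. Its Dirichlet form is $\frac14\EE|\nabla\phi|^2$, defined on the Gaussian Sobolev space.

\begin{lem}\label{lem:hardy}
If $\phi$ belongs to this space and vanishes a.s.\ outside $\calH_L(\G)$, then
\[
\EE|\nabla\phi|^2\ge\tfrac12\big(\e^{ML^2}-4\big)\,\EE\phi^2 .
\]
\end{lem}

\begin{proof}
Let $\G'\Subset\G$ be a smooth connected domain, $z_0\in\G'$ and $m=\tau_{\G'}(z_0)$. Since $m$ can be arbitrarily close to $M$, it suffices to prove the bound with $m$ in place of $M$. We may assume that $\e^{mL^2}>4$.

Put $X=|F_L^*(z_0)|$, and let $\omega$ be the harmonic measure of $\G'$ at $z_0$. On the hole event, $\log|F_L^*|-L^2\tau_{\G'}$ is harmonic in $\G'$. By Jensen's inequality,
\begin{equation}\label{eq:jensen}
\int|F_L^*|^{-2}\diff\omega\ge\e^{2mL^2}X^{-2}\qquad\text{on }\calH_L(\G).
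\end{equation}

Fix $z\in\partial\G'$ and decompose
\[
F_L=\zeta k_z+F^\perp,\qquad\zeta=F_L^*(z),\qquad k_z(x)=\e^{L^2(x\bar z-|z|^2/2)} .
\]
Here $\zeta$ is the coordinate of $\xi$ along a unit vector, and $F^\perp$ is independent of $\zeta$ and vanishes at $z$. Condition on $F^\perp$. Let $S$ be the image under $-F^\perp/k_z$ of the component of $\G$ containing $\G'$. Almost surely, $S$ is open and connected and contains $0$. If $\zeta\in S$, then $F_L$ has a zero in $\G$.

So $\phi$, as a function of $\zeta$, vanishes on an arc of almost every circle $|\zeta|=r$ with $r<\sup_{x\in S}|x|$. On these circles, Wirtinger's inequality gives $\int|\partial_\theta\phi|^2\diff\theta\ge\frac14\int\phi^2\diff\theta$. Since $|k_z^*|\le1$, we have $|F^\perp(z_0)/k_z(z_0)|\ge X-|\zeta|$. Hence $X>2|\zeta|$ implies $|\zeta|<\sup_{x\in S}|x|$, and
\[
\EE|\nabla\phi|^2\ge\tfrac14\,\EE\big[\phi^2|\zeta|^{-2};\,X>2|\zeta|\big]\ge\tfrac14\,\EE\big[\phi^2\big(|F_L^*(z)|^{-2}-4X^{-2}\big)^+\big].
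\]
Averaging over $z$ with respect to $\omega$ and using \eqref{eq:jensen}, we get
\[
\EE|\nabla\phi|^2\ge\tfrac14\big(\e^{2mL^2}-4\big)\,\EE\big[\phi^2X^{-2}\big].
\]

For a function $g$ on $\C$, the substitution $\psi=g\e^{-|\zeta|^2/2}$ gives
\[
\int|\nabla g|^2\e^{-|\zeta|^2}=\int\big(|\nabla\psi|^2+(|\zeta|^2-2)\psi^2\big).
\]
Applied in the coordinate $F_L^*(z_0)$, this yields $\EE|\nabla\phi|^2\ge\EE[(X^2-2)\phi^2]$. We add the two bounds and use $aX^{-2}+X^2\ge2\sqrt a$:
\[
2\,\EE|\nabla\phi|^2\ge\Big(\sqrt{\e^{2mL^2}-4}-2\Big)\EE\phi^2\ge\big(\e^{mL^2}-4\big)\EE\phi^2 .\qedhere
\]
\end{proof}

\subsection{The persistence exponent}

\begin{proof}[Proof of Theorem~\ref{thm:dyn}]
{\sc Step 1.} We begin with the upper bound. Let $-\mathcal L$ be the generator of $\xi(t)$, and $\chi$ the indicator of the complement of $\calH_L(\G)$. By the Feynman--Kac formula,
\[
\PP(\calH_L(\G;t))\le\big\langle1,\e^{-t(\mathcal L+k\chi)}1\big\rangle,\qquad k>0 .
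\]
As $k\to\infty$, the corresponding closed forms increase to the restriction of the Dirichlet form to $\{\phi:\chi\phi=0\}$. By the monotone convergence theorem for forms \cite{Simon}, the semigroups converge strongly to the semigroup of this restriction, extended by zero to the orthogonal complement of its domain. Lemma~\ref{lem:hardy} bounds the norm of the limit by $\exp(-\frac t8(\e^{ML^2}-4))$.

\smallskip\noindent{\sc Step 2.}
For the lower bound, we construct a zero-free function near which the process can stay. If smooth open sets $\G'\Supset\G$ decrease to $\overline\G$, their torsion functions converge weakly in $H^1$ to $\tau_\G$, since $|\partial\G|=0$. Given $\epsilon>0$, Hartogs' lemma lets us fix such a set with $\max\tau_{\G'}<M+\epsilon$.

Apply \S\ref{ss:comp} with $B\Supset\G'$ and $v=-\tau_{\G'}$. The measure $\mu=\chi_B\mu_v$ is positive and vanishes in $\G'$. Choose $z_1,\dots,z_N\in\supp\mu$ with $L^{-2}\sum\delta_{z_j}\to\mu$, and put
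\[
F=\e^{-ML^2/2}a_NP_\bz=\sum_{n\ge0}b_na_nz^n,\qquad\delta=\e^{-(M/2+\epsilon)L^2}.
\]
By \eqref{eq:pot}, \eqref{eq:stirling} and \S\ref{ss:pot}, for large $L$ we have $|F^*|\ge\e^{-(M/2+o(1))L^2}$ on $\overline\G$ and $|F^*|\le\delta^{-1}$ on $\overline B$. By \eqref{eq:cauchy}, $\sum|b_n|^2\le CL^3\delta^{-2}$. By \eqref{eq:CS}, the event $\calH_L(\G;t)$ occurs whenever
\[
|\xi_n(s)-b_n|\le(1+n)\delta\qquad\text{for all }n\ge0\text{ and }0\le s\le t .
\]

\smallskip\noindent{\sc Step 3.}
For $t\ge1$, $\eta>0$ and $b\in\C$ we have
\[
\PP\Big(\sup_{0\le s\le t}|\xi_n(s)-b|\le\eta\Big)\ge\exp\big(-Ct(|b|^2+\eta^{-2})\big).
\]
For $b=0$ and $t=1$ this is the small ball estimate for Brownian motion, since $\e^{s/2}\xi_n(s)$ is a Brownian motion at time $\e^s$. The Gaussian correlation inequality \cite{Royen} extends it to $t\ge1$. The case $b\ne0$ follows from the Cameron--Martin formula and the symmetry of the ball, because the constant path $b$ has squared Cameron--Martin norm $O(t|b|^2)$.

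Multiplying over $n$ gives $\PP(\calH_L(\G;t))\ge\exp(-CtL^3\e^{(M+2\epsilon)L^2})$ for large $L$ and all $t\ge1$.
\end{proof}

\section{The shapes of forbidden regions}\label{s:shape}

\subsection{A sufficient condition for extremality}

\begin{lem}\label{lem:verif}
Let $\Omega$ be a bounded open set, $\G\Subset\Omega$ an analytic hole, and $\nu$ a positive measure with compact support in $\G$. Suppose that $w$ vanishes outside $\Omega$ and that $\Delta w=2\chi_\Omega-2\pi\nu$ in $\C$. Suppose also that a Lipschitz function $v\ge0$ satisfies
\[
v=w\text{ outside }\G,\qquad\Delta v=2\text{ in }\G,\qquad v=0\text{ on }\supp\nu .
\]
Then $v=v_\G$, and $\Omega$ is the forbidden region of $\G$.
\end{lem}

\begin{proof}
The difference $w-v$ is the Green potential of $\nu$ in $\G$. Hence $\mu_v=\hat\nu+\frac1\pi\chi_{\C\setminus\Omega}\diffA$, where $\hat\nu$ is the balayage of $\nu$ to $\partial\G$. For $u\in\calK_\G$ the function $u-v$ is harmonic in $\G$, so by convexity
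\[
J(u)-J(v)\ge4\pi\int(u-v)\,\diff\mu_v=4\pi\int u\,\diff\nu+4\int_{\C\setminus\Omega}u\ge0 .\qedhere
\]
\end{proof}

\subsection{Prescribing the nodes}\label{ss:atoms}
Let $\mu$ be a compactly supported positive measure with continuous potential. Choose finitely supported positive measures $\sigma_n\to\mu$ on $\supp\mu$, and put $h_n=U^\mu-U^{\sigma_n}$. By \S\ref{ss:pot}, $h_n\to0$ in $W^{1,1}_{\rm loc}$ and locally uniformly off $\supp\mu$, and $h_n\ge-o(1)$ on compact sets.

\begin{lem}\label{lem:nodes}
Let $\Lambda$ be a finite subset of a disk $B$, let $\eta>0$, and put $u=\min\{\frac12\dist(\cdot,\Lambda)^2,\eta\}$. There are functions $u_n:B\to[0,\infty]$ such that:
\begin{enumerate}
\item[(i)] $\Delta u_n=2-2\pi\sigma_n$ in $B$, where $\sigma_n\ge0$ has finite support disjoint from $\Lambda$;
\item[(ii)] $u_n=0$ on $\Lambda$, and $u_n\ge u/2$ in $B$;
\item[(iii)] $u_n\to u$ in $W^{1,1}(B)$, and uniformly near $\Lambda$.
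\end{enumerate}
\end{lem}

\begin{proof}
As a minimum of functions with Laplacian at most $2$, the function $u$ has $\mu_u\ge0$. Also $\mu_u$ vanishes near $\Lambda$. Form $h_n$ as above from $\mu=\chi_B\mu_u$.

By Hermite interpolation, there are polynomials $q_n\to0$ of bounded degree such that $h_n-\Re q_n$ and its gradient vanish on $\Lambda$. Put $u_n=u+h_n-\Re q_n$. On a fixed small disk about $\lambda\in\Lambda$, Cauchy's estimates give $|u_n-u|\le o(1)|z-\lambda|^2$. Elsewhere, $u$ is bounded below by a positive constant and $u_n\ge u-o(1)$. So (ii) holds for large $n$, while (i) and (iii) are clear.
\end{proof}

\subsection{Construction of the holes}

\begin{proof}[Proof of Theorem~\ref{thm:shape}\,{\rm(a)}]
Let $\Omega=\Omega_\nu$ and $\Lambda=\supp\nu$. The function $w=U^{\chi_\Omega/\pi}-U^\nu$ is positive in $\Omega$ and zero elsewhere \cite{Sakai1}. Take $B\Supset\Omega$ and $u_n$ from Lemma~\ref{lem:nodes}, and put
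\[
\tilde u=u_n+\Re\Big(t\prod_{\lambda\in\Lambda}(z-\lambda)^2\Big),\qquad\G=\{z\in\Omega:\tilde u<w\},
\]
where $t\in\C$ is so small that $\tilde u\ge u/4$. Then $\Lambda\subset\G\Subset\Omega$.

The function $w-\tilde u$ is harmonic on $\Omega'=\Omega\setminus(\Lambda\cup\supp\sigma_n)$. It tends to $+\infty$ at $\Lambda$ and to $-\infty$ at $\supp\sigma_n$, and it is negative near $\partial\Omega$. So its zero set is compact in $\Omega'$. As a function of $(z,t)$ it is a submersion, because the product does not vanish on $\Omega'$. By Sard's theorem we may choose $t$ so that $0$ is a regular value of $w-\tilde u$. Then $\G$ is analytic, and Lemma~\ref{lem:verif} applies with $v=\tilde u$ in $\G$.

Now suppose that $\Omega$ is connected. Take a polygonal path in $\Omega$ through all the nodes, and choose $\eta$ so that $w>2\eta$ near it. By (iii), $u_n\to u$ uniformly on small disks about the nodes. By (iii) and Fubini's theorem, a subsequence also converges uniformly on a small translate of the path, which meets all these disks. For suitable $n$ and small $t$, all the nodes therefore lie in one component of $\G$. By the maximum principle for $w-\tilde u$, every component contains a node. So $\G$ is connected.
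\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:shape}\,{\rm(b)}]
Let $\Omega$ be the forbidden region of $\G$, with $C^1$ boundary. By Lemma~\ref{lem:struct}, $v_\G$ is $C^{1,1}$ near $\partial\Omega$, vanishes outside $\Omega$, and has $\Delta v_\G=2$ in $\Omega\setminus\overline\G$. So $\bar z-2\partial v_\G$ is holomorphic in $\Omega\setminus\overline\G$ and equals $\bar z$ on $\partial\Omega$. By Sakai's theorem \cite{Sakai2}, a $C^1$ boundary that admits such a function is real-analytic.

Conversely, let $\Omega$ be analytic and put $d=\dist(\cdot,\C\setminus\Omega)$. For a system $\Gamma$ of analytic curves, let $S_\Gamma$ be the local solution of $\Delta S=2$ with $S=|\nabla S|=0$ on $\Gamma$. By the Cauchy--Kovalevskaya theorem, there is a small $t_0>0$ such that the functions $S_t=S_{\{d=t\}}$, $0<t\le t_0$, and $S_0=S_{\partial\Omega}$ exist near the closure of the collar $\{0<d<t_0\}$. There they have the form
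\[
S_t=r_t^2,\qquad r_t=(d-t)\big(1+O(|d-t|)\big),
\]
where $r_t(z)$ is jointly real-analytic in $(z,t)$ and $\partial_tr_t\ne0$. Let $\epsilon>0$ be much smaller than $t_0$.

\smallskip\noindent{\sc Step 1.}
We construct $w$ and $\nu$. Let $g=\min\{S_{2\epsilon},t_0^2/4\}$ on the collar and $g=t_0^2/4$ on the rest of $\Omega$. In $\Omega$, the measure $\mu_g$ is positive and supported in $\{d\ge t_0/3\}$. Apply \S\ref{ss:atoms} to this measure, and add a small constant to $h_n$. We get a function $h>0$ on $\overline\Omega$ such that
\[
\Delta(g+h)=2-2\pi\nu_1\quad\text{in }\Omega,
\]
where $\nu_1\ge0$ has finite support $\Lambda\subset\{d\ge t_0/3\}$. Within distance $t_0/4$ of $\partial\Omega$, the function $h$ is harmonic and as small as we please.

In the strip $\{0<d<2\epsilon\}$, the equation $S_0=g+h$ reads
\[
r_0+r_{2\epsilon}=\frac{h}{r_0-r_{2\epsilon}} .
\]
Choose first $\epsilon$ and then $h$ small. This equation is then a small perturbation of $2r_0=0$, uniformly in a fixed complex neighbourhood of $\partial\Omega$. It defines a system $\Gamma$ of analytic curves on which $d=(1+o(1))\epsilon$, and $S_\Gamma$ exists on the whole strip.

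Put $w=0$ outside $\Omega$, $w=S_0$ between $\partial\Omega$ and $\Gamma$, and $w=g+h$ on the rest of $\Omega$. Then $w\ge0$. Near $\Gamma$ we have $w=\min\{S_0,g+h\}$. Hence $\Delta w=2\chi_\Omega-2\pi\nu$, where $\nu$ is the sum of $\nu_1$ and a positive measure on $\Gamma$.

\smallskip\noindent{\sc Step 2.}
We construct the hole. In the variable $x=d/\epsilon\in[0,2]$, the functions $S_0$, $S_\Gamma$ and $g+h$, divided by $\epsilon^2$, are $C^1$-close to $x^2$, $(x-1)^2$ and $(x-2)^2$. Therefore
\[
\G_0=\{0<d<2\epsilon,\ S_\Gamma<w\}
\]
is a union of analytic annuli around $\Gamma$, with boundary curves near $x=\frac12$ and $x=\frac32$.

Next, form $\tilde u$ from $\Lambda$ as in part (a), with $\eta=1$. On $\{d=2\epsilon\}$ we have $w=h$, while $\tilde u\ge u/4$ is bounded below in terms of $t_0$ alone. So $\tilde u>w$ there. As in part (a), for a suitable $t$ the set
\[
\G_1=\{d>2\epsilon,\ \tilde u<w\}
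\]
is analytic, contains $\Lambda$, and has compact closure in $\{d>2\epsilon\}$. Lemma~\ref{lem:verif} now applies to $\G=\G_0\cup\G_1$, with $v=S_\Gamma$ in $\G_0$ and $v=\tilde u$ in $\G_1$.
\end{proof}

\subsection{An obstruction for Jordan domains}

\begin{proof}[Proof of Theorem~\ref{thm:obstr}]
We use two facts from \cite[Theorem~1.6 and the proof of Lemma~6.2]{NW}. For a $C^2$ Jordan domain with forbidden region $\Omega_\nu$, the singular part of $\mu_\G$ is $\sum\rho_\lambda\omega_\lambda$, where $\omega_\lambda$ is the harmonic measure of $\G$ at $\lambda$. Also, the nodes lie in the interior coincidence set, which in our notation is $\{z\in\G:v_\G(z)=0\}$. There is no ambiguity in $\nu$, since a finitely supported measure is determined by its potential near infinity.

Assume that $\lambda_1=0$, and put $d=\dist(0,\partial\G)$. As $v_\G\ge0=v_\G(0)$, Jensen's formula gives
\[
\int_0^t\mu_\G(\D(0,r))\,\frac{\diff r}r\le\frac{t^2}2,\qquad t>0 .
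\]
Hence $\mu_\G(\D(0,r))\le\e r^2$. Since $\G$ is simply connected, Beurling's projection theorem bounds $\omega_0(\D(0,2d))$ below by an absolute constant. It follows that $d\ge c\sqrt{\rho_{\lambda_1}}$.

In $\D(0,d)$ write $v_\G=\frac12|z|^2-\Re f$, with $f$ holomorphic and $f(0)=0$. Since $\Re f\le d^2/2$, the Borel--Carath\'eodory inequality gives $|f'''|\le C/d$ on $\D(0,d/2)$.

Suppose that the three nodes lie on a circle $|z-a|=r$. If $r\ge d/4$ we are done. Otherwise they all lie in $\D(0,d/2)$. They are minima of $v_\G$, so
\[
f'(\lambda_j)=\bar\lambda_j=\bar a+\frac{r^2}{\lambda_j-a},\qquad j=1,2,3 .
\]
The second divided difference of $f'$ at these points is thus $r^2/\prod_j(\lambda_j-a)$, which has modulus $1/r$. By the Hermite--Genocchi formula, this modulus is at most $\frac12\sup_{\D(0,d/2)}|f'''|$. Hence $r\ge2d/C$, and the theorem follows.
\end{proof}

\begin{thebibliography}{99}
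\bibitem{AR} K. Adhikari and N. K. Reddy, \emph{Hole probabilities for finite and infinite Ginibre ensembles}, Int. Math. Res. Not. (2017), 6694--6730.
\bibitem{ASZ} S. Armstrong, S. Serfaty and O. Zeitouni, \emph{Remarks on a constrained optimization problem for the Ginibre ensemble}, Potential Anal. 41 (2014), 945--958.
\bibitem{BZ} J. E. Brothers and W. P. Ziemer, \emph{Minimal rearrangements of Sobolev functions}, J. Reine Angew. Math. 384 (1988), 153--179.
\bibitem{CM} D. Cioranescu and F. Murat, \emph{A strange term coming from nowhere}, in: Topics in the Mathematical Modelling of Composite Materials, Birkh\"auser, 1997, 45--93.
\bibitem{DGW} T.-C. Dinh, S. Ghosh and H. Wu, \emph{Hole event for random holomorphic sections on compact Riemann surfaces}, arXiv:2402.11672.
\bibitem{Du} Y.-H. Du, \emph{Hole phenomenon of Gaussian analytic functions with power-exponential weights}, arXiv:2602.24193.
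\bibitem{GN} S. Ghosh and A. Nishry, \emph{Gaussian complex zeros on the hole event: the emergence of a forbidden region}, Comm. Pure Appl. Math. 72 (2019), 3--62.
\bibitem{Hor} L. H\"ormander, \emph{Notions of Convexity}, Birkh\"auser, 1994.
\bibitem{Hough} J. B. Hough, \emph{Large deviations for the zero set of an analytic function with diffusing coefficients}, arXiv:math/0510237.
\bibitem{HKPV} J. B. Hough, M. Krishnapur, Y. Peres and B. Vir\'ag, \emph{Zeros of Gaussian Analytic Functions and Determinantal Point Processes}, Amer. Math. Soc., 2009.
\bibitem{KS} D. Kinderlehrer and G. Stampacchia, \emph{An Introduction to Variational Inequalities and Their Applications}, Academic Press, 1980.
\bibitem{N} A. Nishry, \emph{Asymptotics of the hole probability for zeros of random entire functions}, Int. Math. Res. Not. (2010), 2925--2946.
\bibitem{NW} A. Nishry and A. Wennman, \emph{The forbidden region for random zeros: appearance of quadrature domains}, Comm. Pure Appl. Math. 77 (2024), 1766--1849. Numbering refers to arXiv:2009.08774.
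\bibitem{PS} G. P\'olya and G. Szeg\H{o}, \emph{Isoperimetric Inequalities in Mathematical Physics}, Princeton Univ. Press, 1951.
\bibitem{Royen} T. Royen, \emph{A simple proof of the Gaussian correlation conjecture extended to some multivariate gamma distributions}, Far East J. Theor. Stat. 48 (2014), 139--145.
\bibitem{Sakai1} M. Sakai, \emph{Quadrature Domains}, Lecture Notes in Math. 934, Springer, 1982.
\bibitem{Sakai2} M. Sakai, \emph{Regularity of a boundary having a Schwarz function}, Acta Math. 166 (1991), 263--297.
\bibitem{Simon} B. Simon, \emph{A canonical decomposition for quadratic forms with applications to monotone convergence theorems}, J. Funct. Anal. 28 (1978), 377--385.
\bibitem{ST} M. Sodin and B. Tsirelson, \emph{Random complex zeroes, III. Decay of the hole probability}, Israel J. Math. 147 (2005), 371--379.
\bibitem{Tal} G. Talenti, \emph{Elliptic equations and rearrangements}, Ann. Scuola Norm. Sup. Pisa (4) 3 (1976), 697--718.
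\bibitem{W} H. F. Weinberger, \emph{Remark on the preceding paper of Serrin}, Arch. Rational Mech. Anal. 43 (1971), 319--320.
\bibitem{ZZ} O. Zeitouni and S. Zelditch, \emph{Large deviations of empirical measures of zeros of random polynomials}, Int. Math. Res. Not. (2010), 3935--3992.
\end{thebibliography}

\end{document}
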